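\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Aa}{\mathcal{A}}\newcommand{\Bb}{\mathcal{B}}\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Gg}{\mathcal{G}}\newcommand{\Hh}{\mathcal{H}}\newcommand{\Kk}{\mathcal{K}}
\newcommand{\Ll}{\mathcal{L}}\newcommand{\Mm}{\mathcal{M}}\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Tt}{\mathcal{T}}\newcommand{\Ww}{\mathcal{W}}\newcommand{\Yy}{\mathcal{Y}}
\newcommand{\HH}{\mathfrak{H}}\newcommand{\Gh}{\widehat{G}}\newcommand{\gh}{\widehat{\mathfrak{g}}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}\newcommand{\pH}{{}^{\mathrm{p}}\mathrm{H}}
\newcommand{\bD}{\mathbf{\Delta}}
\DeclareMathOperator{\Bun}{Bun}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
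\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Wh}{Wh}\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}\DeclareMathOperator{\cl}{cl}\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\id}{id}\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Independence of $\ell$ for cusp forms]{Independence of $\ell$ for the Langlands decomposition of elliptic cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that V.~Lafforgue's decomposition of cusp forms over a function field is independent of $\ell$, above elliptic parameters whose geometric and arithmetic monodromy groups agree. We allow any split semisimple group, any level and any characteristic, for curves of genus at least two. More generally, the decomposition by irreducible geometric parameters is independent of $\ell$. Hecke operators need not separate these summands. Instead, we use companions of perverse sheaves and Hamiltonian deformations of Hecke eigensheaves.
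\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation and main results}

Let $X$ be a smooth projective geometrically connected curve over $k=\mathbb{F}_q$, and $G$ a split semisimple group over $k$. Fix a finite subscheme $N_0\subset X$, and let $C$ be the $\mathbb{Q}$-vector space of cusp forms on $\Bun_{G,N_0}(k)$. For each prime $\ell\nmid q$, V.~Lafforgue \cite{Laf18} constructed a decomposition
\begin{equation}\label{decomp}
C\otimes\Qb_\ell=\bigoplus_\sigma\HH_\sigma,
\end{equation}
indexed by conjugacy classes of semisimple parameters $\sigma\colon\pi_1(X\setminus N_0)\to\Gh(\Qb_\ell)$. It is cut out by excursion operators, which come from monodromy on $\ell$-adic cohomology. Lafforgue conjectured that it is nevertheless defined over $\Qb$, independent of $\ell$, and indexed by motivic parameters \cite[Conjecture 12.12]{Laf18}, \cite[\S10]{LafICM}. Questions of this type motivate the motivic Satake equivalences of \cite{RS,CvdHS}, and their extension to ramified groups by van den Hove \cite{vdH}, which was our starting point.

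When Hecke eigenvalues determine $\sigma$, as for $\mathrm{GL}_n$, there is nothing to prove. In general, they only determine the conjugacy class of each element $\sigma(\gamma)$ \cite{Bla,Lar}. For example, the adjoint representation gives two embeddings $\mathrm{PGL}_3\to\mathrm{SO}_8$ which differ by a reflection. They are conjugate element by element, but not conjugate.

Let us recall the earlier work. Scholze \cite{Sch} used motives to prove the local analogue of the conjecture. On the Galois side, Drinfeld \cite{Dri18} showed that the set of parameters is independent of $\ell$. Gaitsgory--Lin--Reeves \cite{GLR} deduced the same for the abstract excursion algebra, without reference to its action on automorphic forms. For $N_0=\varnothing$ and suitable characteristics, Gaitsgory--Raskin \cite{GR} describe that action for each fixed $\ell$. To our knowledge, the global decompositions for different $\ell$ have not been compared beyond what Hecke operators and local parameters give.

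Recall that $\sigma$ is \emph{elliptic} if its centralizer is finite. Our main result is the following.

\begin{thm}\label{main}
Assume $X$ has genus at least $2$. Let $\sigma$ be an elliptic parameter occurring in \eqref{decomp}, such that the image of the geometric fundamental group is Zariski dense in the image of $\sigma$. Then $\HH_\sigma$ is defined over $\Qb$. Moreover, for every prime $\ell'\nmid q$ and every field isomorphism $\iota\colon\Qb_\ell\cong\Qb_{\ell'}$, there is an $\ell'$-adic parameter $\sigma'$ with $\iota(\HH_\sigma)=\HH_{\sigma'}$.
\end{thm}

The density assumption holds whenever the Zariski closure of the image of $\sigma$ is connected, as in the example above. We deduce the theorem from a statement without this assumption. A \emph{geometric parameter} is a semisimple homomorphism $\tau$ from the geometric fundamental group to $\Gh(\Qb_\ell)$. It is \emph{irreducible} if it lies in no proper parabolic, or equivalently if $\gh^\tau=0$. Let $\HH_\tau$ be the sum of the $\HH_\sigma$ for which $\sigma$ restricts to a conjugate of $\tau$.

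\begin{thm}\label{geometric}
Assume $X$ has genus at least $2$, and let $\tau$ be irreducible with $\HH_\tau\neq0$. Then for every $\iota\colon\Qb_\ell\cong\Qb_{\ell'}$, there is an irreducible $\ell'$-adic geometric parameter $\tau'$ with $\iota(\HH_\tau)=\HH_{\tau'}$.
\end{thm}

\begin{rmk}
This is not the whole of Lafforgue's conjecture. We do not treat curves of genus at most $1$, nor geometrically reducible parameters, which include the non-tempered ones. Without the density assumption, we do not separate parameters having both the same geometric restriction and the same Hecke eigenvalues. Finally, we do not show that $\sigma'$ is the companion of $\sigma$ in the sense of \cite{Dri18}, but only that their Frobenius classes match.
\end{rmk}

\subsection{Outline and strategy of proof}

Excursion operators are not known to be induced by algebraic cycles, so we do not use motives. We use companions, which preserve everything that can be read off from traces of Frobenius. Conjugacy of two parameters is not such a property. However, it is a closed condition, and traces do detect it when the monodromy is Zariski dense. We will therefore deform to that case.

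More precisely, we single out \emph{generic diagonal} perverse sheaves on $\Bun_{G,N}^4$. Heuristically, their spectral support is the whole locus where the first and third parameters agree. They are a variant of Kontsevich's multiplication kernels \cite{Kon}, and are characterized by their trace functions. We show that the square of the projector onto $\HH_\tau$ is accounted for by constituents of their Hecke transforms. Passing to companions then shows that $\iota(\HH_\tau)$ has a single $\ell'$-adic geometric parameter.

After some recollections in Section \ref{sec-hecke}, we pass in Section \ref{sec-whit} to a category on which Hecke functors are t-exact. Exactness modulo degenerate objects goes back to \cite{Gai} and \cite{FR}; see \cite{GLaR,OAI} for related results on temperedness.

In Section \ref{sec-koszul} we construct a finite Koszul complex of Hecke functors, which turns any sheaf into a Hecke-lisse one. This plays the role of Beilinson's spectral projector \cite{AGKRRV}. As in \cite{FGV}, the necessary vanishing is deduced from the arithmetic correspondence.

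In Section \ref{sec-ham} we deform eigensheaves along the Hamiltonian directions of Goldman's symplectic structure \cite{Gol}, using the determinant line bundle. A similar local-to-global commutator relation appears in work of Liu--Wang \cite{LW}. Generic diagonal sheaves are introduced in Section \ref{sec-diag}, and the theorems are proved in Section \ref{sec-proof}.

\subsection{Notation}

We write $\Lambda=\Qb_\ell$ and $k_n=\mathbb{F}_{q^n}$, and let $p$ be the characteristic of $k$. We fix $q^{1/2}\in\Lambda$ and a nontrivial additive character of $k$, and transport both along $\iota$. Sheaves live over $\overline{k}$ unless a Weil structure is specified, and $t_P$ is the trace function of a Weil complex $P$. We omit irrelevant Tate twists. The local system attached to a representation $V$ and a parameter $\tau$ is $V_\tau$.

Fix a closed point $y\notin N_0$, and let $N=N_0+n_yy$ for a large integer $n_y$. We set $\Yy_0=\Bun_{G,N_0}$, $\Yy=\Bun_{G,N}$ and $U=X\setminus N$, which is affine. Let $j\colon U\to X$ be the inclusion and $\pi=\pi_1(U_{\overline{k}})$. Projections to $\Yy$ are denoted by $f$.

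\section{Hecke functors and shtukas}\label{sec-hecke}

\subsection{Perverse sheaves and companions}

For a variety $S$, let $D(\Yy\times S)$ consist of the complexes which are bounded and constructible on each quasi-compact open, and each of whose \emph{constituents} admits a Weil structure over some $k_n$. Here a constituent is a simple subquotient of a perverse cohomology sheaf. Only finitely many of them meet a given quasi-compact open.

Every simple Weil perverse sheaf $P$ is pure after a twist. It has a \emph{companion}, i.e., a simple $\ell'$-adic Weil perverse sheaf $P'$ with $t_{P'}=\iota t_P$ over all extensions of the base field \cite{LafL,Dri12,Zhe}. This gives a bijection between the simple objects for $\ell$ and $\ell'$. The constituents of a Weil complex which is perverse, or pure, are determined by its trace functions. Hence, if two such complexes have matching traces, their constituents are companions.

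\subsection{Hecke functors}

For a finite set $I$ and a representation $W$ of $\Gh^I$, the Satake sheaf of $W$ defines
\[H_W\colon D(\Yy\times S)\to D(\Yy\times S\times U^I),\qquad H_{\mathbf 1}P=P\boxtimes\Lambda.\]
These functors preserve purity, commute with each other and with pushforwards in $S$, and are compatible with fusion. For a representation $V$ of $\Gh$, the functors $H_V$ and $H_{V^\vee}$ are biadjoint over $U$. We write $H_{V,x}$ for the fiber at $x\in U(\overline{k})$. We also allow $W=V\otimes E$ for a local system $E\in D(U)$, and then put $H_W=H_V\otimes E$ and $W_\tau=V_\tau\otimes E$.

The functors $P\mapsto f_!(H_WP\otimes\Mm)$, for $\Mm\in D(U^I)$, assemble into an action of an idempotent complete symmetric monoidal stable $\infty$-category $\Tt$. This is the Ran version of $\mathrm{Rep}(\Gh)$, cf.~\cite{AGKRRV}. A parameter $\tau$ gives a symmetric monoidal functor $\Phi\mapsto\Phi_\tau$ on $\Tt$, sending the above object to $R\Gamma_c(U^I,W_\tau\otimes\Mm)$.

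If $\Phi$ has a Weil structure, the Lefschetz formula gives $t_{\Phi P}=z_\Phi t_P$. Here $z_\Phi$ is a Hecke operator away from $N$, whose eigenvalue at a parameter $\sigma$ is $\tr(\Fr\mid\Phi_\sigma)$. Each $\Phi$ has \emph{finite propagation}: the restriction of $\Phi P$ to a quasi-compact open depends only on the restriction of $P$ to some quasi-compact open.

Finally, consider on the Hecke stack the ratio of the lines $\det R\Gamma(X,\mathrm{ad})$ of the new and the old bundle. Its first Chern class defines
\[\partial_V\colon H_V\to H_V[2](1).\]
This is natural in $V$, and $\partial_{V\otimes V'}=\partial_V\star1+1\star\partial_{V'}$. The line bundle or its inverse is relatively ample, so relative hard Lefschetz applies to $\partial_V$.

\subsection{Cohomology of shtukas}

Let $\Hh^m_{I,W}$ be the $m$-th compactly supported cohomology sheaf on $U^I$ of the stack of shtukas over $k_n$. Thus $\Hh^0_\varnothing=C_c(\Yy(k_n))$. We will use the following facts, at both levels $N$ and $N_0$.
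\begin{enumerate}
\item[(S1)] The sheaves $\Hh^m_{I,W}$ are ind-lisse and carry an action of the $I$-th power of the Weil group. This defines excursion operators on $C_c(\Yy(k_n))$, extending those on cusp forms \cite{Xue1,Xue2}.
\item[(S2)] The Hecke operators $T_{V,v}$ at a rational point $v$ extend to endomorphisms over all of $U^I$. If there is one leg, the Frobenius at $v$ is a root of $\sum_i(-1)^iT_{\wedge^iW,v}Z^{\dim W-i}$ \cite[Propositions 6.2 and 7.1]{Laf18}.
\item[(S3)] Under the Petersson pairing, $\HH_\sigma$ pairs nontrivially only with the summand of the Chevalley twist of $\sigma$ \cite{Li}.
\item[(S4)] Every Hecke eigenfunction has the eigenvalues of a representation induced from a cuspidal representation of a Levi subgroup, which can be taken proper if the function is not cuspidal \cite{MW}. So it has a parameter in the dual Levi. The local restrictions of this parameter are given, up to semisimplification, by \cite{GL}.
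\item[(S5)] There is a quasi-compact open $\Yy^\circ\subset\Yy$ which supports all cusp forms over all $k_n$ \cite{Har}.
\end{enumerate}

\begin{lem}\label{class}
Let $P$ be a Weil complex on $\Yy$ over $k_n$, let $T\to U^I$ be a morphism, and $\Mm$ a local system on $T$. Any morphism $s\colon H_WP|_T\otimes\Mm\to P\boxtimes\Lambda[-m]$ induces a map
\[\cl(s)\colon\Hh^m_{I,W}|_T\otimes\Mm\to\Lambda.\]
This is compatible with base change, with fusion, and with precomposition by morphisms of any degree between Satake sheaves. For $I=\varnothing$, the functional $\cl(\id)$ is the pairing with $t_P$.
\end{lem}
\begin{proof}
Let $K_W$ be the $!$-pushforward of the Satake sheaf to $\Yy\times\Yy\times U^I$. By adjunction, $s$ is a map $K_W|_T\otimes\Mm\to\mathbb{D}P\boxtimes P\boxtimes\Lambda[-m]$. Restrict it to the graph of Frobenius, and compose with $\mathbb{D}P\otimes\Fr^*P\cong\mathbb{D}P\otimes P\to\omega_\Yy$. Now push forward to $T$. By base change the source becomes the cohomology of shtukas, which gives $\cl(s)$ and its compatibilities. The last statement is the computation of local terms for Frobenius \cite{GV}.
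\end{proof}

\section{Whittaker averaging and t-exactness}\label{sec-whit}

\subsection{The averaging functor}

Let $v$ be a geometric point above $y$, with uniformizer $\varpi$. Let $J$ be the $\varpi^{-\check\rho}$-conjugate of the pro-unipotent radical of the standard Iwahori subgroup at $v$, with a generic character $\chi$. For dominant $\lambda$, the $J$-orbit of $\varpi^\lambda$ in the affine Grassmannian is an affine space, carrying a rank one $(J,\chi)$-equivariant local system. By the geometric Casselman--Shalika formula \cite{BGMRR}, its $!$- and $*$-extensions agree, and the resulting perverse sheaves satisfy $\Ww_0\star\mathrm{IC}_\lambda\cong\Ww_\lambda$. (It suffices to know this for the adjoint group.)

Choose $n_y$ such that the congruence subgroup of level $n_y$ lies in $\ker\chi$. Convolution with $\Ww_0$ at all points above $y$, suitably shifted, gives a functor
\[\Wh\colon D(\Yy_0\times S)\to D(\Yy\times S).\]
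It commutes with Hecke functors over $U$ and with pushforwards in $S$. By cleanness and Artin vanishing, $\Wh$ and $\Wh\circ H_{V,v}$ are t-exact and preserve purity.

On functions, $\Wh$ is a Hecke operator at $y$, so it commutes with excursion operators. It is injective on cusp forms whose Satake parameter $s$ at $y$ is tempered. Indeed, on spherical vectors it averages over a compact open subgroup of the unipotent radical, against an unramified Whittaker character. The result is nonzero, since the Whittaker functional takes the value $\prod_{\alpha>0}(1-q_y^{-1}\alpha(s))\neq0$ on the spherical vector \cite{CS}.

\begin{dfn}
Let $\Aa(S)$ be the category of perverse sheaves on $\Yy\times S$ each of whose constituents is a summand of $\Wh(P)$ for some simple $P$. Let $D_\Aa$ be the corresponding category of complexes, and write $\Aa=\Aa(\mathrm{pt})$.
\end{dfn}

Since $\Wh$ is t-exact, $D_\Aa$ is stable under Hecke functors, pushforwards in $S$, and the action of $\Tt$.

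\subsection{Exactness of Hecke functors}

\begin{prop}\label{exact}
The functors $H_{V,x}$ and $H_V[1]$ are t-exact on $D_\Aa$. In particular, they preserve weight filtrations and semisimple objects.
\end{prop}
\begin{proof}
Let $P$ be simple on $\Yy_0\times S$, and let $Q$ be a simple summand of $\pH^m(H_{V,x}P)$ with $m>0$. We claim that $\Wh(Q)=0$. By hard Lefschetz, this will show that $\Wh(H_{V,x}P)$ is perverse.

Hard Lefschetz gives maps $Q[m]\to H_{V,x}P$ and $H_{V,x}P[2m]\to Q[m]$, whose composite with $\partial_V^m$ in between is the identity. Put $W=V\otimes V^\vee$. By duality, $\partial_V^m$ corresponds to a morphism of Satake sheaves over $X\setminus N_0$, giving
\[\vartheta\colon H_{\mathbf 1}\to H_W[2m](m),\]
and $\partial_V^m$ on $H_{V,x}P$ factors through $\vartheta_x$ applied to $H_{V,x}P$. By naturality of $\vartheta_x$, it follows that $\vartheta_x\colon Q\to H_{W,x}Q[2m]$ has a left inverse $s$.

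Choose $k_n$ over which $Q$, $x$ and $v$ are defined. For $h\in C_c(\Yy_0(k_n))$, the class $\vartheta(h)$ is a section of $\Hh_W^{2m}$, on whose fiber at $v$ Frobenius acts by $q^{nm}$. By (S2), the Hecke operator
\[z=\sum_i(-1)^iq^{-nmi}\,T_{\wedge^iW,v}\]
kills this fiber. By (S1), the section $z\vartheta(h)$ vanishes everywhere. It equals $\vartheta(zh)$, as this holds away from $v$. Applying $\cl(s)$ over each $k_n$-point of $S$, Lemma \ref{class} shows that $t_Q$ is orthogonal to $zh$. As $W$ is self-dual, we get $zt_Q=0$.

The same holds over every extension of $k_n$. Hence
\[\sum_i(-1)^i\big[\Wh(H_{\wedge^iW,v}Q)(mi)\big]=0\]
in the Grothendieck group. The terms are perverse and pure of distinct weights, so each vanishes. Taking $i=0$ proves the claim.

Now let $P\in\Aa(S)$ be simple, and let $Q[m]$ be a simple summand of the pure complex $H_VP[1]$. If $Q$ dominates $U$, restricting to a general $x$ gives $m=0$. If $Q$ is supported over a point $x$, restricting to $x$ gives $m=1$. But then $Q[-1]$ is also a summand by hard Lefschetz, which is impossible. So $H_VP[1]$ is perverse.
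\end{proof}

\section{Koszul complexes of Hecke functors}\label{sec-koszul}

\subsection{A uniform bound on ramification}

We need a bound on Swan conductors which does not depend on the residue field.

\begin{lem}\label{swan}
Let $M$ be a split reductive group, $V$ a representation of $\widehat M$, and $m\geq1$. Let $\Pi$ be an irreducible representation of $M(k_n(\!(t)\!))$ with a vector fixed by the $m$-th congruence subgroup, and let $\varphi$ be its parameter from \cite{GL}. Then the slopes of $V_\varphi$ are bounded in terms of $p$, $m$ and $\dim V$.
\end{lem}
\begin{proof}
For $b>m$, let $a$ be the automorphism $t\mapsto t+t^b$, with derivative $a'=1+bt^{b-1}$. By the Cartan decomposition, $a$ preserves every double coset of the congruence subgroup. So it fixes $\Pi$, and by transport of structure it fixes $\varphi$.

Let $\rho$ be the part of $V_\varphi$ of largest slope $s>0$, let $d=\dim\rho$, and put $\nu=\lceil s/2\rceil$. By \cite[Th\'eor\`eme 4.6]{DH}, there is an element $\gamma$, unique modulo $1+(t^\nu)$, such that
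\[\epsilon(\rho\otimes\eta,\psi)=\eta(\gamma)\epsilon(\rho,\psi)\]
for all characters $\eta$ of slope less than $s/2$. Take $\psi$ attached to $dt$. As $a$ fixes $\rho$ and multiplies $dt$ by $a'$, we get
\[a(\gamma)/\gamma\equiv(a')^d\pmod{t^\nu}.\]

Write $\gamma(t+u)/\gamma(t)=1+\sum_{i\geq1}\gamma_iu^i$, so that $\mathrm{val}(\gamma_i)\geq-i$, and set $w(b)=\min_i(\mathrm{val}(\gamma_i)+ib)$. Then $a(\gamma)/\gamma-1$ has valuation at least $w(b)$, with equality if the minimum is attained once. Put $b_1=m+2+2dp$, and suppose that $\nu>db_1$.

If $b\leq b_1$ is prime to $p$, then $(a')^d-1$ has valuation at most $d(b-1)$, and hence $w(b)\leq d(b-1)$. As $w$ is increasing, we get $w(b)\leq db$ for all $m<b<b_1$. In this range only indices $i\leq2d$ can attain the minimum, so it is attained twice for fewer than $2d$ values of $b$. Thus it is attained once for some $b$ divisible by $p$. For this $b$ we have $a'=1$, so $\nu\leq w(b)\leq db$, a contradiction.
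\end{proof}

\subsection{Exact Hecke functors of finite rank}

Let $W=V\otimes E$, and let $j_x$ be the inclusion of $U\setminus x$. We define
\[\Phi_{W,x}P=f_!(H_WP\otimes j_{x*}\Lambda)[1].\]
The residue at $x$ gives a morphism $\res\colon\Phi_{W,x}\to H_{W,x}(-1)$ in $\Tt$, with fiber $f_!H_W[1]$.

For $P\in\Aa$, the complex $f_!H_WP[1]$ lies in perverse degrees $0$ and $1$, since $U$ is an affine curve. Its top cohomology is the maximal quotient of $H_WP$ which is constant along $U$, and $H_{W,x}P$ surjects onto it. Hence $\Phi_{W,x}$ is t-exact on $D_\Aa$, and this quotient is the cokernel of $\res$. Similarly, the fiber of $\Phi_{W,x}$ at any parameter is concentrated in degree $0$.

We call an object of $\Tt$ \emph{flat} if it is obtained from the $\Phi_{W,x}$ and $H_{W,x}$ by direct sums, tensor products and exterior powers. Flat objects act t-exactly on $D_\Aa$.

\begin{lem}\label{finite}
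If $\Ee$ is flat, then $\wedge^d\Ee$ acts by zero on $\Aa$ for $d\gg0$.
\end{lem}
\begin{proof}
Let $\sigma$ be the parameter of a Hecke eigenfunction on $\Yy(k_n)$. By (S4), Lemma \ref{swan} and the Grothendieck--Ogg--Shafarevich formula, $\dim\Ee_\sigma$ is bounded independently of $\sigma$ and $n$. Let $d$ exceed this bound. Then $z_{\wedge^d\Ee}$ vanishes on the spectrum of $L^2(\Yy(k_n))$, so it is the zero operator. Thus, for simple $P\in\Aa$, the perverse sheaf $(\wedge^d\Ee)P$ has vanishing trace functions, and is zero.
\end{proof}

Given a flat $\Ee$ and a morphism $\phi\colon\Ee\to\mathbf 1$, choose $d$ as in this proof, and define the \emph{Koszul complex} $\Kk(\phi)=\mathrm{Sym}^d(\mathrm{cone}(\phi))$. It has a filtration with graded pieces $\wedge^i\Ee[i]$, and receives a map from $\mathbf 1$. We say that $\phi$ \emph{vanishes on} $P\in\Aa$ if $\Ee P\to P$ is zero. By exactness, this property passes to subquotients.

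\begin{lem}\label{koszul}
For any $P\in D_\Aa$, the map $\phi$ vanishes on every constituent of $\Kk(\phi)P$. If $\phi$ vanishes on $\Bb\in\Aa$, then $\Bb\to\Kk(\phi)\Bb$ has a retraction.
\end{lem}
\begin{proof}
We may assume $P$ is perverse. Then $\Kk(\phi)P$ is the realization of the complex of perverse sheaves $\cdots\to(\wedge^2\Ee)P\to\Ee P\to P$, which is not truncated by Lemma \ref{finite}. The wedge product is a null-homotopy for the action of $\phi$ on this complex. If $\phi$ vanishes on $P$, all its differentials are zero.
\end{proof}

We will apply this to the minors of $\res$. For $r\geq1$ and $c=\dim W-r+1$, let
\[\phi_{W,r,x}\colon\wedge^c\Phi_{W,x}\otimes\big(\wedge^cH_{W,x}(-1)\big)^\vee\to\mathbf 1\]
be the adjoint of $\wedge^c\res$. Its fiber at $\tau$ vanishes exactly when $\dim H^2_c(U,W_\tau)\geq r$.

\subsection{Constant parts}

Let $P\in\Aa$ be simple. Consider the ind-object $\widetilde P=H_{\Oo(\Gh),x}P$. It carries a $\Gh$-action with invariants $P$, and $H_{V,x}\widetilde P=V\otimes\widetilde P$. Its $\Gh$-finite endomorphisms form the algebra
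\[A_P=\bigoplus_{V\text{ irreducible}}\Hom(P,H_{V,x}P)\otimes V^\vee,\]
whose center we denote by $Z_P$. We have $A_P^{\Gh}=\Lambda$ and $\End(H_{V,x}P)=(A_P\otimes\End V)^{\Gh}$.

The \emph{constant part} of the semisimple object $H_WP$ is the sum of its summands of the form $P_1\boxtimes\Lambda$. The fiber at $x$ of the projector onto it is an idempotent matrix $e_W$ over $A_P$.

\begin{lem}\label{constant}
\begin{enumerate}
\item The ring $Z_P$ is reduced and contains the entries of $e_W$. The rank $\rk_P(W)$ of $e_W$ is constant on $\Spec Z_P$ and independent of $x$.
\item If $\phi_{W,r,x}$ vanishes on $P$, then $\rk_P(W)\geq r$.
\item For every $\Lambda$-point $z$ of $Z_P$, there is a reductive subgroup $\Gamma_z\subset\Gh$ such that each $e_V(z)$ is the canonical projector onto $V^{\Gamma_z}$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) A nonzero map $P\to H_{V,x}P$ has a left inverse. So $A_P$ has no nonzero proper $\Gh$-stable ideal, and $Z_P$ is reduced. The projector onto the constant part is natural in semisimple objects. It commutes with $H_{V,x}$, since by adjunction this functor also preserves the property of having no constant summand. Hence the entries of $e_W$ are central. The rank of $e_W$ is its trace, which lies in $Z_P^{\Gh}=\Lambda$.

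The rank is at least $r$ if and only if $\wedge^re_W\neq0$. This means that the sign character of the symmetric group occurs in the constant part of $H_{W^{\boxtimes r}}P$ over $U^r$, a condition which does not involve $x$.

(2) On semisimple objects, the image of $\res$ is the image of $1-e_W$. By exactness of $\Phi_{W,x}$, the image of $\wedge^c\res$ is that of $\wedge^c(1-e_W)$. So $1-e_W$ has rank less than $c$.

(3) The subspaces $V^z=\mathrm{im}\,e_V(z)$ are functorial in $V$, and fusion gives $V^z\otimes V'^z\subset(V\otimes V')^z$. By adjunction, $e_{V^\vee}$ is the transpose of $e_V$, so $V^z$ and $(V^\vee)^z$ are in perfect duality. Thus $\bigoplus_VV^z\otimes V^\vee$ is a subalgebra of $\Oo(\Gh)$, stable under translation and without nonzero proper stable ideals. Such an algebra is the ring of functions on an affine homogeneous space \cite{Mag}. The corresponding stabilizer is reductive by Matsushima's criterion.
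\end{proof}

As $Z_P$ has countable dimension over the uncountable field $\Lambda$, the Nullstellensatz holds for it. So identities in $Z_P$ can be checked on $\Lambda$-points.

\subsection{Hecke-lisse sheaves}

We call a simple $Q\in\Aa$ \emph{Hecke-lisse} if every $H_VQ$ is a sum of objects $Q_1\boxtimes E$, with $E$ a local system. Let $\Bb$ have finite length and Hecke-lisse constituents. By the K\"unneth formula for $\Ext^0$ and $\Ext^1$, the sheaf $H_V\Bb$ then amounts to a continuous action of $\pi$ on $H_{V,x}\Bb$.

We can now apply Drinfeld's construction, as explained in \cite[\S6]{LZ}. The actions of $\pi$ on $H_{V,x}\widetilde\Bb=V\otimes\widetilde\Bb$ make $\widetilde\Bb$ an equivariant module over the functions on $\Hom(\pi,\Gh)$. Invariant functions act on $\Bb$ by excursion operators. On a simple object they act by a character, i.e., by a geometric parameter.

Let $\tau$ be irreducible, with finite centralizer $\Sigma$. Let $\Ll_\tau$ be the category of finite length objects whose constituents are Hecke-lisse with parameter $\tau$. The universal deformation ring $R$ of $\tau$ is a power series ring over $\Lambda$, with tangent space $H^1(U,\gh_\tau)$. We choose the universal deformation $\tau_R\colon\pi\to\Gh(R)$ equivariantly for $\Sigma$.

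An \emph{eigensheaf} is an $R$-module $\Bb$ in $\Ll_\tau$, with tensor-compatible isomorphisms $H_V\Bb\cong\Bb\boxtimes_RV_{\tau_R}$. Eigensheaves form a category $\Ll_\tau^\sharp$ with an action of $\Sigma$. If $R$ acts through a homomorphism to an Artinian algebra $B$ acting on $\Bb$, we say that $\Bb$ is an eigensheaf \emph{over} $B$. We then write $\tau_B$ for the induced parameter and $V_B$ for $V_{\tau_B}$.

\begin{lem}\label{lisse}
\begin{enumerate}
\item We have $\Ll_\tau\simeq(\Ll_\tau^\sharp)^\Sigma$, and the forgetful functor $\Ll_\tau^\sharp\to\Ll_\tau$ corresponds to induction. Each simple $Q\in\Ll_\tau$ is a summand of an eigensheaf over $\Lambda$.
\item Simple Hecke-lisse sheaves with different parameters have no nonzero $\Ext$ groups between them.
\item If a simple $Q\in\Ll_\tau$ has a Weil structure over $k$, the cuspidal projection of $t_Q$ lies in the summand $\HH_\tau$ of level $N$.
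\item The support of every simple $Q\in\Ll_\tau$ meets $\Yy^\circ$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) As $\tau$ is irreducible, $\widetilde\Bb$ is supported on a finite thickening of the orbit of $\tau$. By Luna's slice theorem, the formal neighbourhood of this orbit is $\Gh\times^\Sigma\operatorname{Spf}R$. Restricting to the slice gives a $\Sigma$-equivariant eigensheaf $\Bb^\sharp$ with $H_{V,x}\Bb=(\Bb^\sharp\otimes V)^\Sigma$, and this is the equivalence. The object $\Bb^\sharp$ has finite length, because $H_{V,x}Q$ is semisimple with finite-dimensional endomorphism algebra for simple $Q$. Finally, $\mathfrak m_RQ^\sharp$ is a proper equivariant subobject of $Q^\sharp$, and hence zero.

(2) By adjunction, the local systems $\Ext^m(Q_1,H_WQ_2)$ and $\Ext^m(H_{W^\vee}Q_1,Q_2)$ on $U^I$ agree, compatibly with fusion. So the excursion operators on $\Ext^m(Q_1,Q_2)$ can be computed from either variable.

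(3) Apply Lemma \ref{class} to the local systems $\Mm=\Hom(H_WQ,Q)$ on $U^I$ and their evaluation maps. The resulting pairings are $\pi^I$-equivariant and compatible with fusion. So $t_Q$, viewed as a functional, is an eigenvector for all excursion operators attached to elements of $\pi$. We conclude by (S3). Here we normalize $H_W$ so that no Chevalley twist appears.

(4) Over a large enough $k_n$, the sheaf $Q$ has a Weil structure, and $\tau$ extends to a parameter $\sigma$ commuting with $\Sigma$. By (1), $Q^\sharp$ is then a Weil eigensheaf for $\sigma$. Twisting its Weil structure by $s\in\Sigma$ gives a Weil eigensheaf for $\sigma s^{\deg}$, and $t_Q$ is the average of the resulting trace functions. These are Hecke eigenfunctions whose adjoint local system has no trivial constituent. So they are cuspidal by (S4) and Chebotarev's theorem. Since $t_Q\neq0$ for some $n$, we conclude by (S5).
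\end{proof}

\subsection{The projector}

Fix irreducible representations $V_1,\dots,V_b$ of $\Gh$ whose sum is faithful. Let $\tau$ be an irreducible geometric parameter which extends to a parameter over $k$. Any such extension has semisimple monodromy group, so it is pure of weight $0$ by \cite{LafL}.

Let $V$ range over $\gh,V_1,\dots,V_b$. Let $E$ range over the irreducible constituents of $V_\tau$, with multiplicity $m_E$, and let $x$ range over the geometric points above a fixed closed point of $U$. We let $\phi\colon\Ee\to\mathbf 1$ be the sum of all the maps $\phi_{V\otimes E^\vee,m_E,x}$, and put $\Kk=\Kk(\phi)$. Frobenius permutes the summands of $\Ee$, and scalar automorphisms of $E$ act trivially on them. So $\Kk$ has a canonical Weil structure over $k$.

\begin{prop}\label{projector}
\begin{enumerate}
\item For $P\in D_\Aa$, the complex $\Kk P$ has finite length, and its constituents are Hecke-lisse with irreducible parameters.
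\item There is a quasi-compact open $\Yy^1$ such that $\Kk P=0$ whenever $P\in D_\Aa$ is supported outside $\Yy^1$.
\item The map $\phi$ vanishes on the simple objects of $\Ll_\tau$.
\item The eigenvalue of $z_\Kk$ at any parameter $\sigma$ extending $\tau$ is nonzero.
\end{enumerate}
\end{prop}
\begin{proof}
Let $Q$ be a constituent of $\Kk P$. By Lemmas \ref{koszul} and \ref{constant}, we have $\rk_Q(V\otimes E^\vee)\geq m_E$. By Schur orthogonality, the projector of $H_VQ$ onto its summands of the form $Q_1\boxtimes E$ is $\dim E$ times the partial trace of $e_{V\otimes E^\vee}$. So at every point of $U$, it is an idempotent matrix over $Z_Q$ of rank at least $m_E\dim E$. These ranks add up to at least $\dim V$. Hence $H_VQ$ is a sum of objects $Q_1\boxtimes E$.

As the $V_i$ are jointly faithful, $Q$ is Hecke-lisse. Taking $V=\gh$ shows that its parameter is irreducible. By Lemma \ref{lisse}(4), all constituents of $\Kk P$ meet $\Yy^\circ$. This gives (1), and also (2) by finite propagation. Part (3) follows from $\phi_\tau=0$.

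For (4), put $W=V\otimes E^\vee$. The fiber of $\Phi_{W,x}$ at $\sigma$ has weights at most $2$, and its weight $2$ part has dimension $\dim W-m_E=c-1$. So its $c$-th exterior power has weights less than $2c$, and $\Ee_\sigma$ has negative weights. The eigenvalue in question is $\det(1-\Fr\mid\Ee_\sigma)\neq0$.
\end{proof}

\section{Hamiltonian deformations}\label{sec-ham}

From now on, $X$ has genus at least $2$.

\subsection{A commutator formula}

Let $\delta\colon U\to U^2$ be the diagonal. For $\omega\in\End_{\Gh}(V\otimes W)$, we write $\omega[\delta]$ for the composite
\[H_{V\boxtimes W}\to\delta_*H_{V\otimes W}\xrightarrow{\omega}\delta_*H_{V\otimes W}\to H_{V\boxtimes W}[2],\]
where the last arrow is the Gysin map.

\begin{lem}\label{commutator}
There is a nondegenerate invariant tensor $\Omega\in\gh\otimes\gh$ such that, under $H_VH_W\cong H_{V\boxtimes W}\cong H_WH_V$, we have
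\[H_V(\partial_W)-\partial_WH_V=\Omega[\delta].\]
\end{lem}
\begin{proof}
Both terms come from degree $2$ endomorphisms of the Satake sheaf of $V\boxtimes W$ over $U^2$. Off the diagonal, the two convolution stacks and their line bundles agree. As the Satake sheaf is universally locally acyclic, the difference is therefore $\Omega_{V,W}[\delta]$ for some $\Omega_{V,W}\in\End_{\Gh}(V\otimes W)$. This element is unique. Indeed, pushing forward along the Beilinson--Drinfeld Grassmannian recovers $\Omega_{V,W}\otimes[\delta]$, and $[\delta]\neq0$ in $H^2(U^2)$ since the genus is positive.

Uniqueness shows that $\Omega_{V,W}$ is natural in both variables. It is a derivation in $V$, by moving $\partial_W$ past two functors one at a time. It is a derivation in $W$ because $\partial$ is. So it is given by an invariant tensor $\Omega$.

To compute $\Omega$, consider the modification of a $T$-bundle by dominant coweights $\lambda$ and $\mu$ at the two legs. This section over $U^2$ lies in the open Schubert cell. On it, the two line bundles differ by $\Oo(\delta)^{\pm\sum_\alpha\langle\alpha,\lambda\rangle\langle\alpha,\mu\rangle}$. Hence $\Omega$ acts on $V_{\lambda+\mu}\subset V_\lambda\otimes V_\mu$ through the Killing form, up to sign. In particular, it is nondegenerate.
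\end{proof}

Choose an equivariant retraction $\End(\gh)\to\gh$ of $\mathrm{ad}$. We define
\[\theta\colon H_{\mathbf 1}\to H_{\gh^\vee\otimes\gh}\xrightarrow{\partial_{\gh}}H_{\gh^\vee\otimes\gh}[2]\to H_{\gh}[2].\]
It does not matter whether $\partial_{\gh}$ acts on the inner or the outer factor, since $\delta^*[\delta]\in H^2(U)=0$.

\subsection{Deforming eigensheaves}

Let $\Bb$ be an eigensheaf over $B$, and let $\xi\in H^1_c(U,\gh_B)$, with image $\overline\xi\in H^1(U,\gh_B)$. The map $\theta$ gives $\Bb\boxtimes\Lambda\to\Bb\boxtimes_B\gh_B[2]$. Contracting with $\xi$, using the form dual to $\Omega$, and integrating over $U$, we get a class $\theta_\xi\in\Ext^1_B(\Bb,\Bb)$.

\begin{prop}\label{deform}
The class $\theta_\xi$ is represented by an extension $0\to\Bb\to\Bb'\to\Bb\to0$ of eigensheaves. The sheaf $\Bb'$ is an eigensheaf over $B[\epsilon]/\epsilon^2$ with parameter $\tau_B+\epsilon\overline\xi$, where $\epsilon$ acts by $\Bb'\to\Bb\to\Bb'$.
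\end{prop}
\begin{proof}
Contract the identity of Lemma \ref{commutator} with $\xi$ in the leg of $\theta$. With a suitable sign in the contraction, we get
\begin{equation}\label{KS}
H_V(\theta_\xi)=\theta_\xi\otimes1+1\otimes\overline\xi_V\quad\text{in }\Ext_B^1(\Bb\boxtimes_BV_B,\Bb\boxtimes_BV_B).
\end{equation}

By Lemma \ref{lisse}(1), we can write $\theta_\xi=\sum_{s\in\Sigma}\theta_s$, where $\theta_s$ is an extension of eigensheaves between $\Bb$ and its twist by $s$. We have $H_{V,x}(\theta_s)=\theta_s\otimes s$. So the fiber of \eqref{KS} at $x$ reads $\sum_s\theta_s\otimes s=\theta_\xi\otimes1$ for every $V$. Hence $\theta_s=0$ for $s\neq1$, and we get $\Bb'$.

The action of $R$ on $\Bb'$ differs from the action through $\tau_B+\epsilon\overline\xi$ by a derivation, i.e., by a class $\zeta\in H^1(U,\gh_B)\otimes_B\End_B(\Bb)$. The extension class of $H_V\Bb'$ is then $\theta_\xi\otimes1+(\overline\xi+\zeta)_V$. By \eqref{KS} we have $\zeta_V=0$. Taking $V=\gh$, so that $\gh$ is a summand of $\End V$, we get $\zeta=0$.
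\end{proof}

\subsection{Density}

Since $H^2_c(U,\gh_\tau)=0$, the $R$-module $H^1_c(U,\gh_{\tau_R})$ is free and commutes with base change. Each of its elements $\xi$ gives a derivation $D_\xi$ of $R$, characterized by the fact that $\gamma\mapsto D_\xi(\tau_R(\gamma))\tau_R(\gamma)^{-1}$ represents $\overline\xi$.

Let $\mathfrak p$ be the largest proper ideal of $R$ which is stable under all $D_\xi$. It consists of the elements all of whose iterated derivatives lie in $\mathfrak m_R$. It is prime, since we are in characteristic $0$.

For a representation $W$ of $\Gh$, let $F_W\subset R$ be the ideal generated by the maximal minors of the map $w\mapsto(\tau_R(\gamma)w-w)_{\gamma\in\pi}$. By Cramer's rule, $F_W$ kills $(M\otimes_RW_{\tau_R})^\pi$ for every $R$-module $M$.

\begin{lem}\label{density}
If $W^{\Gh}=0$, then $F_W\not\subset\mathfrak p$.
\end{lem}
\begin{proof}
Let $K$ be the fraction field of $R/\mathfrak p$. If $F_W\subset\mathfrak p$, there is a nonzero $\pi$-invariant vector $w\in W_K$. Applying $D_\xi$ to $\tau_R(\gamma)w=w$ shows that the cocycle $\overline\xi\cdot w$ is a coboundary in $W_K$.

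The parameter over $K$ is irreducible, because $\tau$ is and flag varieties are proper. Hence $W_K$ is semisimple, and $\overline\xi$ becomes a coboundary in the nonzero quotient $\mathfrak q=\gh_Kw$ of $\gh_K$.

Choose a valuation ring of $K$ dominating $R/\mathfrak p$, with residue field $\kappa$, and let $\mathfrak q^\circ$ be the image in $\mathfrak q$ of the obvious lattice in $\gh_K$. Its reduction $\overline{\mathfrak q}$ is a nonzero quotient of $\gh_\tau\otimes\kappa$, so it has no invariants. A vector of $\mathfrak q$ with integral coboundary is therefore integral. Thus $\overline\xi$ is a coboundary in $\mathfrak q^\circ$, and in $\overline{\mathfrak q}$.

Since $\gh_\tau$ is semisimple, it follows that $H^1_c(U,E)\to H^1(U,E)$ vanishes for some irreducible summand $E$ of $\gh_\tau$. But the image of this map is $H^1(X,j_*E)$, which has dimension at least $(2g-2)\dim E>0$, where $g$ is the genus.
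\end{proof}

\section{Diagonal sheaves}\label{sec-diag}

We now apply the previous sections to the group $G^4$, so that $\Aa$ consists of sheaves on $\Yy^4$. We write $H^{(i)}_V$ for the Hecke functors in the $i$-th factor. For $i=2,4$ we use the transposed Hecke correspondences, which amounts to twisting $V$ by the Chevalley involution.

\subsection{Diagonal structures}

An \emph{$(i,i')$-diagonal structure} on a Weil complex $P\in D_\Aa$ is a system of Frobenius-equivariant isomorphisms $H^{(i)}_VP\cong H^{(i')}_VP$ over $U$, natural in $V$ and compatible with tensor products.

\begin{lem}\label{transport}
Diagonal structures are inherited under Hecke functors, pushforwards in $S$, and the functors $\mathrm{gr}^W\pH^m$. If $P$ has an $(i,i')$-diagonal structure and $Q$ is a Hecke-lisse constituent with parameter $(\tau_1,\dots,\tau_4)$, then $\tau_i$ and $\tau_{i'}$ are conjugate.
\end{lem}
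\begin{proof}
All these operations commute with $H_V$; for the last one, this is Proposition \ref{exact}. So we may assume $P$ is pure and perverse, hence semisimple. Let $P_1$ be the sum of its Hecke-lisse summands with the same parameter as $Q$. By adjunction, $H_VP_1$ is the sum of those summands $Q_1\boxtimes E$ of $H_VP$ for which $Q_1$ is Hecke-lisse with this parameter. Hence the diagonal structure preserves $P_1$. So the excursion operators for the factors $i$ and $i'$ agree on $P_1$.
\end{proof}

The basic example is the following. Let $\Delta$ be the $!$-pushforward of $\Lambda$ along the diagonal of $\Yy_0$, and put
\[\bD=\Wh(\Delta\boxtimes\Delta)\in D_\Aa.\]
Both $H^{(1)}_V\Delta$ and $H^{(2)}_V\Delta$ are the kernel $K_V$ from the proof of Lemma \ref{class}. This gives $(1,2)$- and $(3,4)$-diagonal structures on $\bD$. Transposition exchanges the old and the new bundle, so it changes the sign of $\partial$. Hence, under these structures,
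\begin{equation}\label{sign}
\theta^{(1)}=-\theta^{(2)},\qquad\theta^{(3)}=-\theta^{(4)}\qquad\text{on }\bD.
\end{equation}

\subsection{Generic diagonal sheaves}

In what follows, $V\boxtimes V'$ acts through the factors $1$ and $3$.

\begin{dfn}
A simple $P\in\Aa$ is \emph{generic diagonal} if
\begin{enumerate}
\item $\rk_P(V_i\boxtimes V_i^\vee)>0$ for $i=1,\dots,b$, and
\item $\rk_P(V\boxtimes V')=0$ for all irreducible $V,V'$ with $V'\not\cong V^\vee$.
\end{enumerate}
We let $\Gg$ be the smallest class of simple objects of $\Aa$ and $\Aa(X)$ which contains the generic diagonal sheaves, and is closed under taking constituents of
\[H_{W,x}P,\qquad j_!H_WP,\qquad f_*P_1\qquad(P\in\Aa,\ P_1\in\Aa(X)).\]
\end{dfn}

In particular, if $P\in\Gg\cap\Aa$, then all constituents of $\Phi_{W,x}P$, and hence of any Koszul complex applied to $P$, lie in $\Gg$.

\begin{prop}\label{generic}
\begin{enumerate}
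\item Passing to companions preserves $\Gg$, and preserves Hecke-lisse sheaves.
\item If $Q\in\Gg$ is Hecke-lisse with parameter $(\tau_1,\dots,\tau_4)$, then $\tau_1$ and $\tau_3$ are conjugate.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The complexes $\Wh(P)$, $H_WP$, $H_{W,x}P$ and $f_*P_1$ are pure, and $j_!H_WP[1]$ is perverse. Their trace functions are obtained from those of $P$, $P_1$ and $W$ by formulas which do not involve $\ell$. So their constituents correspond under companions. Being generic diagonal, or Hecke-lisse, is a condition on which summands of $H_WP$ are constant, respectively external products. Both are therefore preserved.

(2) By Lemma \ref{transport}, it suffices to show that a generic diagonal $P$ is a constituent of a sheaf with a $(1,3)$-diagonal structure.

Let $z$ be a $\Lambda$-point of $Z_P$, and $\Gamma\subset\Gh^2$ the projection of $\Gamma_z$ to the factors $1$ and $3$. Taking $V$ or $V'$ trivial in the second condition shows that $\Gamma$ surjects onto both factors. So its intersection with either factor is normal in $\Gh$. By the first condition this intersection has an invariant vector in each $V_i$, so it acts trivially on each $V_i$ and is trivial. Thus $\Gamma$ is the graph of an automorphism. By the second condition this automorphism fixes all irreducible representations, so it is inner.

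Consequently, $e_{\gh\boxtimes\gh}$ sends all points of $Z_P$ into a single orbit, isomorphic to $\Gh_{\mathrm{ad}}$. This orbit is closed, since its stabilizer is reductive and of finite index in its normalizer. As $Z_P$ is reduced, we get an equivariant morphism $\Spec Z_P\to\Gh_{\mathrm{ad}}$. Put
\[P^+=\big(\widetilde P\otimes_{\Oo(\Gh_{\mathrm{ad}})}\Oo(\Gh)\big)^{\Gh^4}.\]
This is a semisimple perverse sheaf containing $P$. The tautological point of $\Gh$ gives tensor-compatible isomorphisms $H^{(1)}_{V,x}P^+\cong H^{(3)}_{V,x}P^+$.

At each point of the reduced ring $Z_P\otimes_{\Oo(\Gh_{\mathrm{ad}})}\Oo(\Gh)$, this isomorphism is a $\Gamma$-invariant vector of $V^\vee\boxtimes V$. So the corresponding map $P^+\to H_{V^\vee\boxtimes V,x}P^+$ lands in the fiber of the constant part, and extends uniquely over $U$. By uniqueness, the extensions remain compatible with tensor products. The construction is canonical, and hence Frobenius-equivariant.
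\end{proof}

\section{Proof of the main theorems}\label{sec-proof}

Fix $\tau$ as in Theorem \ref{geometric}. Let $R$ be its deformation ring, and put $\Ll=\Ll_{(\tau,\tau,\tau,\tau)}$. We now write $\Kk$ for the Koszul complex of the sum of the maps $\phi$ in the four factors. Proposition \ref{projector} holds for it, with the same proof. We call an eigensheaf over $B$ \emph{diagonal} if it has the same parameter $\tau_B$ in all four factors.

\subsection{Specialization from generic diagonal sheaves}

\begin{prop}\label{key}
Every constituent of $\Kk\bD$ which lies in $\Ll$ belongs to $\Gg$.
\end{prop}
\begin{proof}
Let $\Ll_0\subset\Ll$ consist of the objects with constituents in $\Gg$. It is stable under the $H_{V,x}$. For $P\in D_\Aa$ and $\Bb\in\Ll$, let $M(P,\Bb)$ be the graded $\Hom$ in the Verdier quotient of $D_\Aa$ by the triangulated category generated by $\Ll_0$. Equivalently, $M(P,\Bb)=\Hom^*(P,L\Bb)$, where the ind-object $L\Bb$ is the localization of $\Bb$ away from $\Ll_0$.

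If $\Bb$ is an eigensheaf over $B$, then $H_VL\Bb\cong L\Bb\boxtimes_BV_B$, compatibly with tensor products. Indeed, by adjunction and the K\"unneth formula, both sides are the localization of $H_V\Bb$ away from the objects $Q\boxtimes E$ with $Q\in\Ll_0$. So the relative $\Hom$ over $U$ from $H_VP$ to $L\Bb\boxtimes\Lambda$ has cohomology sheaves $M(P,\Bb)\otimes_BV_B^\vee$.

We make two observations.
\begin{enumerate}
\item[(a)] If $\psi$ vanishes on $\Bb$, then $M(\Kk(\psi)P,\Bb)\to M(P,\Bb)$ is surjective. Indeed, apply $\Kk(\psi)$ to a morphism, and compose with the retraction of Lemma \ref{koszul}.
\item[(b)] We have $M(P,\Bb)=0$ for all $\Bb\in\Ll$ if and only if all constituents of $\Kk P$ in $\Ll$ belong to $\Gg$. Indeed, by Proposition \ref{projector}(1) and Lemma \ref{lisse}(2), the second condition means that $M(\Kk P,-)=0$. This implies $M(P,-)=0$, by (a) and Proposition \ref{projector}(3). The converse follows by adjunction, since $H_{W,x}$ and $f_*H_W$ preserve the categories generated by $\Ll$ and by $\Ll_0$.
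\end{enumerate}

Suppose the proposition is false. By (b) and Lemma \ref{lisse}(1), there is an eigensheaf $\Bb_0$ over $\Lambda$ with $M(\bD,\Bb_0)\neq0$. We will show that the modules $M(\bD,\Bb)$ are both torsion and not torsion.

\smallskip
\textbf{(I) For each $z\in R\setminus\mathfrak p$, there is a diagonal eigensheaf $\Bb$ with $z\,M(\bD,\Bb)\neq0$.}

Let $\Bb$ be a diagonal eigensheaf over $B$, and put $M=M(\bD,\Bb)$. The relative $\Hom$ over $U$ from $H^{(1)}_{V^\vee}\bD\cong H^{(2)}_{V^\vee}\bD$ to $L\Bb\boxtimes\Lambda$ can be computed in two ways. Comparing them gives an automorphism $a_V$ of its cohomology sheaves $M\otimes_BV_B$.

The $a_V$ are natural in $V$ and multiplicative for tensor products. Naturality for the symmetry shows that their entries commute. So they define a point of $\Gh$, with values in a commutative subalgebra of $\End_B(M)$, which centralizes $\tau_B$. This centralizer is a closed subscheme of the constant group $\Sigma$. Doing the same for the factors $3$ and $4$, we get a decomposition of $M$ indexed by $\Sigma^2$, natural in $\Bb$. Let $M^1(\Bb)$ be the summand indexed by the identity. After twisting the eigensheaf structure of $\Bb_0$ in the factors $2$ and $4$, we may assume $M^1(\Bb_0)\neq0$.

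Now let $\xi\in H^1_c(U,\gh_B)$. Apply Proposition \ref{deform} to the class $(\xi,\xi,\xi,\xi)$, to get a diagonal eigensheaf $\Bb'$ over $B[\epsilon]$. The connecting map of its long exact sequence sends $\eta\in M$ to $\sum_i\theta_\xi^{(i)}\eta$, and respects the decomposition.

The element $\theta^{(i)}_\xi\eta$ is the contraction with $\xi$ of the class $\theta^{(i)}\eta$. This class lies in $H^1(U,M\otimes_B\gh_B)$, because $H^0$ vanishes by irreducibility and $H^2$ vanishes as $U$ is affine. By \eqref{sign} and naturality of $\theta$, the classes $\theta^{(1)}\eta$ and $-\theta^{(2)}\eta$ correspond under $a_{\gh}$. So their components in $M^1(\Bb)$ agree. The same holds for the factors $3$ and $4$. Hence the connecting map vanishes on $M^1(\Bb)$, and we get an exact sequence
\begin{equation}\label{free}
0\to M^1(\Bb)\to M^1(\Bb')\to M^1(\Bb)\to0.
\end{equation}

Since $z\notin\mathfrak p$, some derivative $D_{\xi_1}\cdots D_{\xi_n}z$ is a unit. Starting from $\Bb_0$, we deform successively along $\xi_1,\dots,\xi_n$. This gives a diagonal eigensheaf $\Bb_n$ over
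\[B_n=\Lambda[\epsilon_1,\dots,\epsilon_n]/(\epsilon_1^2,\dots,\epsilon_n^2).\]
The image of $z$ in $B_n$ is nonzero, since its coefficient of $\epsilon_1\cdots\epsilon_n$ is the residue of $D_{\xi_1}\cdots D_{\xi_n}z$. By \eqref{free} and induction, $\epsilon_1\cdots\epsilon_n$ acts nontrivially on $M^1(\Bb_n)$. This element spans the socle of $B_n$, so $M^1(\Bb_n)$ is faithful, and $z$ does not kill it.

\smallskip
\textbf{(II) There is an ideal $F\not\subset\mathfrak p$ which kills $M(\bD,\Bb)$ for every diagonal eigensheaf $\Bb$.}

Let $\psi$ be the sum of the maps $\phi_{V_i\boxtimes V_i^\vee,1,x}$. It vanishes on diagonal eigensheaves, since $(V_i\otimes V_i^\vee)_B$ has a trivial summand of rank one. By (a), it suffices to find $F$ which kills $M(\Kk(\psi)\bD,\Bb)$.

The complex $\Kk(\psi)\bD$ is a finite extension of shifts of its constituents, and of complexes supported outside $\Yy^1$. The latter contribute nothing, by Proposition \ref{projector}(2) and (b). As $\mathfrak p$ is prime, it suffices to treat a single constituent $P$. If $P$ is generic diagonal, then $M(P,\Bb)=0$ by (b).

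Otherwise, note that $P$ satisfies the first condition in the definition, by Lemmas \ref{koszul} and \ref{constant}. So $H_WP$ has a nonzero summand $P_1\boxtimes\Lambda$, for some $W=V\boxtimes V'$ without invariants under the diagonal copy of $\Gh$. Then $M(P_1,\Bb)$ is a constant summand of the local system $M(P,\Bb)\otimes_BW_B^\vee$. Hence it is killed by $F_{W^\vee}$.

By adjunction and semisimplicity, $P$ is a summand of $H_{W^\vee,x}P_1$. So $M(P,\Bb)$ is a summand of $M(P_1,\Bb)\otimes W$, and is also killed by $F_{W^\vee}$. Finally, $F_{W^\vee}\not\subset\mathfrak p$ by Lemma \ref{density}.

\smallskip
Statements (I) and (II) contradict each other.
\end{proof}

\subsection{Passing to companions}

\begin{proof}[Proof of Theorem \ref{geometric}]
Choose a basis $(h_i)$ of $C\otimes\Lambda$ consisting of Hecke eigenforms and adapted to \eqref{decomp}. Let $(h_i^*)$ be the dual basis for the Petersson pairing. The cuspidal projection of $t_\Delta$ is $\sum_ih_i\otimes h_i^*$.

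Project $t_{\Kk\bD}$ to cusp forms in all four factors, and then to the summand $\HH_\tau$ of level $N$ in the factors $1$ and $3$. The result is $u\otimes u$, where
\[u=\sum_{h_i\in\HH_\tau}c_i\,\Wh(h_i)\otimes\Wh(h_i^*).\]
The scalars $c_i$ are nonzero by Proposition \ref{projector}(4). The Satake parameters of these $h_i$ and $h_i^*$ are tempered, so $\Wh$ is injective on their spans. Hence the first tensor factors of $u$ span $\Wh(\HH_\tau)$.

On the other hand, $t_{\Kk\bD}$ is a finite linear combination of the functions $t_Q$, for Frobenius-stable constituents $Q$ of $\Kk\bD$. These are Hecke-lisse. By Lemma \ref{transport}, their parameters have the form $(\tau_1,\tau_1,\tau_3,\tau_3)$. So by Lemma \ref{lisse}(3), $u\otimes u$ is a linear combination of the cuspidal projections of those $t_Q$ with $Q\in\Ll$.

By Proposition \ref{key}, these $Q$ belong to $\Gg$. By Proposition \ref{generic}, their companions $Q'$ are Hecke-lisse, with the same parameter in the factors $1$ and $3$. These parameters are irreducible. Indeed, the local systems occurring in $H_{\gh}Q'$ are companions of those occurring in $H_{\gh}Q$, and hence nontrivial.

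Write $\iota(u)=\sum_{\tau'}u_{\tau'}$ according to the $\ell'$-adic geometric parameter in the first factor. Since $\iota t_Q=t_{Q'}$, Lemma \ref{lisse}(3) for $\ell'$ gives
\[u_{\tau'}\otimes u_{\tau''}=0\qquad\text{whenever }\tau'\text{ and }\tau''\text{ are not conjugate}.\]
So $\iota(u)=u_{\tau'}$ for a single irreducible $\tau'$. Thus $\Wh(\iota\HH_\tau)$ lies in the summand $\HH_{\tau'}$ of level $N$.

The operator $\Wh$ commutes with the $\ell'$-adic excursion operators, and is injective on the sum of the Hecke eigenspaces meeting $\iota\HH_\tau$. Hence $\iota\HH_\tau\subset\HH_{\tau'}$ at level $N_0$. Applying the same argument to $\tau'$ and $\iota^{-1}$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\tau$ be the geometric restriction of $\sigma$. It is irreducible, since it has the same centralizer as $\sigma$. We claim that $\HH_\sigma$ is the intersection of $\HH_\tau$ with the Hecke eigenspace of $\sigma$.

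Let $\sigma_1$ have the same geometric restriction and the same Hecke eigenvalues as $\sigma$. There is an element $s\in\Sigma$ such that $\sigma_1(w)=\sigma(w)s$ for all $w$ of degree $1$. By Chebotarev's theorem, every character of $\Gh$ takes the same value on $\sigma(w)s$ and $\sigma(w)$. By the density assumption, the Zariski closure of these $\sigma(w)$ contains $1$. So all characters agree on $s$ and $1$. As $s$ has finite order, we get $s=1$, which proves the claim.

The density assumption says that every geometrically trivial constituent of every $V_\sigma$ is trivial. This is preserved by companions. So it also holds for any $\ell'$-adic parameter $\sigma'$ whose Hecke eigenvalues match those of $\sigma$ under $\iota$, and the claim applies to $\sigma'$ as well. Intersecting the equality $\iota\HH_\tau=\HH_{\tau'}$ with this Hecke eigenspace gives $\iota\HH_\sigma=\HH_{\sigma'}$.

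Finally, take $\ell'=\ell$, and let $\iota$ range over $\mathrm{Aut}(\Qb_\ell/\Qb)$. The orbit of the subspace $\HH_\sigma$ is finite, since it consists of summands of \eqref{decomp}. Hence $\HH_\sigma$ is defined over $\Qb$.
\end{proof}

\end{document}
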